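# Prime points on hypersurfaces of degree $d$ in $12\cdot 2^d$ variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an integral form of degree $d\ge3$ in $n$ variables, with singular locus $V_F^*$. We prove the Hardy–Littlewood asymptotic formula for the prime solutions of $F(x)=N$ whenever $n-\dim V_F^*\ge 12\cdot2^d-21$. The best previous conditions had order $d^42^d$ for nonsingular forms and $d^24^d$ in general. Ours has the same order as the best known condition for integer solutions. The proof combines the Cotlar–Stein lemma with a two-frequency version of the differencing method of Diao and Wurzinger.

## 1. Introduction

Let $F\in\mathbb Z[x_1,\dots,x_n]$ be a form of degree $d$, and put
$$V_F^*=\{z\in\mathbb C^n:\nabla F(z)=0\},\qquad \kappa(F)=n-\dim V_F^* .$$
We ask how large $\kappa(F)$ must be to give an asymptotic formula for the number of prime solutions of $F(x)=0$. For $d=2$ there are strong results of Zhao [Z] and Green [G], in nine and eight variables respectively. We assume $d\ge3$ throughout.

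### Previous results

* Cook and Magyar [CM] required $\kappa(F)$ to exceed an exponential tower in $d$.
* Yamagishi [Y1] required $\kappa(F)\ge2^83^45^2d^3(2d-1)^24^d$, and reduced this in [Y2] to $(66+o(1))d^34^d$. Both results use smooth weights.
* Liu and Zhao [LZ] treated nonsingular forms with $n\ge16d^24^d$. Their general condition, as recorded in [DY], is
$$\kappa(F)\ge12d(d-1)4^d+7(d-1)2^d+4d+8.$$
* Diao and Yamagishi [DY] treated nonsingular forms of degree $d\ge4$, with smooth weights, when
$$n\ge\big(24d^2(d-1)^2+7(d-1)\big)2^d+11.$$

For integer solutions, Birch [B] required $\kappa(F)>(d-1)2^d$. Diao and Wurzinger [DW] recently reduced this to $\kappa(F)\ge2^{d+1}-3$.

### New results

Put $m=\min\{d2^d,\ 6(2^d-2)\}$, and note that $m\ge4(2^d-2)$. Our hypothesis is
$$\kappa(F)\ge 2m+3=\min\{d\,2^{d+1}+3,\ \ 12\cdot2^d-21\}.\tag{1.1}$$

Throughout, $\Lambda$ denotes either the von Mangoldt function or its restriction to the primes. A *box* is a product of intervals, and $e(t)=e^{2\pi it}$. For a box $\mathfrak B\subset(0,1]^n$ define
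$$S_q(a)=\frac1{\varphi(q)^n}\sum_{x\in((\mathbb Z/q\mathbb Z)^\times)^n}e\Big(\frac{aF(x)}q\Big),\qquad \Omega(\xi)=\int_{\mathfrak B}e(\xi F(t))\,dt,$$
$$\mathfrak S(N)=\sum_{q\ge1}\sum_{\substack{a\bmod q\\(a,q)=1}}S_q(a)e(-aN/q),\qquad \mathfrak J(u)=\int_{\mathbb R}\Omega(\xi)e(-\xi u)\,d\xi .$$

**Theorem 1.** *Assume (1.1). Then $\mathfrak S$ and $\mathfrak J$ converge absolutely. For every $A>0$, uniformly in $N\in\mathbb Z$ and in the box $\mathfrak B\subset(0,1]^n$,*
$$\sum_{\substack{x\in X\mathfrak B\cap\mathbb Z^n\\F(x)=N}}\Lambda(x_1)\cdots\Lambda(x_n)=\mathfrak S(N)\,\mathfrak J(N/X^d)\,X^{n-d}+O_{F,A}\Big(\frac{X^{n-d}}{(\log X)^A}\Big).$$

**Corollary 2.** *Assume (1.1), and let $w(t)=\prod_i w_i(t_i)$ with nonnegative $w_i\in C^1[0,1]$. There is a constant $c(F,w)$ such that, for every $A>0$,*
$$\sum_{\substack{x\in[1,X]^n\\F(x)=0}}w(x/X)\Lambda(x_1)\cdots\Lambda(x_n)=c(F,w)X^{n-d}+O_{F,w,A}\Big(\frac{X^{n-d}}{(\log X)^A}\Big).$$
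*Suppose that $F$ has a nonsingular zero in $(\mathbb Z_p^\times)^n$ for every prime $p$, and a nonsingular zero in $(0,1)^n$ at which $w>0$. Then $c(F,w)>0$. In particular, for $d\ge3$, Theorem 1.1 of [Y2] holds under (1.1).*

Thus the factor $d^4$ in [DY] is removed, and neither nonsingularity nor a smooth weight is needed. The bound (1.1) is less than six times the bound of [DW] for integer solutions. For $d\ge13$ it is smaller than Birch's.

| $d$ | 3 | 4 | 5 | 6 | 10 |
|---|---|---|---|---|---|
| Best of [LZ] and [DY], nonsingular $F$ | 4,740 | 37,224 | 246,684 | 1,384,651 | 199,130,123 |
| Condition (1.1), any $F$ | 51 | 131 | 323 | 747 | 12,267 |

The main work is a minor arc estimate in which only one variable has to be prime. Write $\mathbb T=\mathbb R/\mathbb Z$ and $L=\log X$, and let $\|t\|$ be the distance from $t$ to $\mathbb Z$. The *height* of $\alpha\in\mathbb T$ is
$$\operatorname{ht}(\alpha)=\min_{r\in\mathbb N}\max\{r,\ X^d\|r\alpha\|\}.$$

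**Theorem 3.** *Assume (1.1), and suppose that $x_n$ occurs in $F$. For every $A>0$ there is $B>0$ such that*
$$\int_{\operatorname{ht}(\alpha)>L^B}\Big|\sum_{\substack{x\in[1,X]^n\\x_n\in\mathcal I}}a_1(x_1)\cdots a_{n-1}(x_{n-1})\Lambda(x_n)e(\alpha F(x))\Big|\,d\alpha\ll_{F,A}X^{n-d}L^{-A},$$
*uniformly for intervals $\mathcal I$ and functions $a_i$ with $|a_i|\le1$.*

### Method and credit

We split the variables as $(y,z,x_n)$ and regard the exponential sum as a bilinear form in the weights on $y$ and $z$, with matrix $T_\alpha$. We show that $T_\alpha$ and $T_\beta$ are almost orthogonal for most pairs $(\alpha,\beta)$. The Cotlar–Stein lemma then gives an $L^1$ bound in which any saving from $x_n$ suffices, however small its exponent.

The division into three blocks, with a small block supplying the saving, comes from [LZ] and [DY]. In those papers the number of variables is inversely proportional to the exponent of the saving.

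The orthogonality estimate builds on [DW], from which we take dilated van der Corput differencing, completion modulo an auxiliary prime, and the use of a second moment to find such a prime. The shift ranges go back to Browning and Prendiville [BP]. We need versions for two frequencies, for a first difference restricted to a subset of the coordinates, and with only logarithmic losses at small height. We prove these in full.

## 2. Notation and quoted results

We take $X$ large. Sums over boxes run over integer points, and $|h|$ is the maximum norm. Implied constants may depend on $F$, $A$ and $\varepsilon$, but not on frequencies, boxes or the parameters $Y,p,q_i$ below. The value of $\varepsilon>0$ may change from line to line.

We write $D_h=h\cdot\nabla$ and $\Delta_h\Phi(x)=\Phi(x+h)-\Phi(x)$. For $I\subset\{1,\dots,n\}$ we identify $\mathbb Z^I$ with the vectors of $\mathbb Z^n$ supported on $I$. The definition of height gives
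$$\operatorname{meas}\{\alpha:\operatorname{ht}(\alpha)\le R\}\le2R^2X^{-d},\qquad \operatorname{ht}(\alpha-\beta)\le2\operatorname{ht}(\alpha)\operatorname{ht}(\beta).\tag{2.1}$$

Besides the Siegel–Walfisz theorem and basic algebraic geometry, we use the following results.

**(A)** (Deligne [De, Théorème 8.4].) Let $g\in\mathbb F_p[s_1,\dots,s_c]$ have degree $\ell\ge2$, with $p\nmid\ell$. Suppose that the partial derivatives of its leading form have no common nonzero zero over $\overline{\mathbb F}_p$. Then $|\sum_{s\bmod p}e(g(s)/p)|\le(\ell-1)^cp^{c/2}$.

**(B)** (Weyl's inequality and Davenport's shrinking lemma; [B, §2] with $d=2$, and [Da, Lemma 12.6].) For a real symmetric $n\times n$ matrix $M$, put
$$\mathcal N(Y)=\#\{h\in\mathbb Z^n:\ |h|<Y,\ \|(Mh)_i\|<Y/X^2\text{ for all }i\}.$$
For every box $\mathcal B\subset[1,X]^n$, every $\zeta\in\mathbb R^n$ and $1\le Y\le X$,
$$\Big|\sum_{x\in\mathcal B}e(\tfrac12x^{\mathsf T}Mx+\zeta\cdot x)\Big|^2\ll_n(XL)^n\mathcal N(X)\ll_n X^{2n}L^nY^{-n}\mathcal N(Y).$$

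**(C)** (A case of Birch [B, Lemma 4.3].) If $G$ is a nonzero integral form of degree $d$ in $s$ variables, there is $\eta>0$ such that $\sum_{x\in[1,X]^s}e(\alpha G(x))\ll_G X^{s-\eta}$ whenever $\operatorname{ht}(\alpha)>X^{1/5}$.

**(D)** Let $f$ be a real polynomial of degree $d$ in one variable, with leading coefficient $\gamma$, and let $(a,r)=1$. If $|\gamma-a/r|<r^{-2}$, then by Harman [Ha, Theorem 1],
$$\sum_{p\le X}(\log p)e(f(p))\ll X^{1+\varepsilon}\big(r^{-1}+X^{-1/2}+rX^{-d}\big)^{4^{1-d}}.$$
By Hua [Hu, Theorem 10], for each $A>0$ there is $\sigma=\sigma(A,d)$ such that $\sum_{p\le X}e(f(p))\ll XL^{-A}$ if $\gamma=a/r$ and $L^\sigma<r\le X^dL^{-\sigma}$. Both bounds are uniform in the other coefficients of $f$.

## 3. Geometry

Let $G$ be a form of degree at least $2$, possibly zero, in $n$ variables over a field $K$. Let $\kappa_I(G)$ be the codimension over $\overline K$ of the cone $\{x:\partial_iG(x)=0\text{ for all }i\in I\}$, and put $\kappa(G)=\kappa_{\{1,\dots,n\}}(G)$.

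Every component of a cone contains the origin. Hence any two cones in the same affine space satisfy
$$\operatorname{codim}(V\cap V')\le\operatorname{codim}V+\operatorname{codim}V'.\tag{3.1}$$

**Lemma 3.1.** *Under (1.1) there is a partition $\{1,\dots,n-1\}=I\sqcup J$ with $\kappa_I(F),\kappa_J(F)\ge m+1$.*

*Proof.* By (3.1), $\kappa_I(F)$ is subadditive in $I$, and adding one index increases it by $0$ or $1$. Thus $\kappa_{\{1,\dots,n-1\}}(F)\ge2m+2$, and some initial segment $I$ has $\kappa_I(F)=m+1$. By subadditivity its complement $J$ has $\kappa_J(F)\ge m+1$. ∎

For $I=\{1,\dots,n\}$, the next lemma appears in [DW] and rests on [BH, Lemma 1].

**Lemma 3.2.** *Let $H\ge1$. Let $K=\mathbb Q$, or $K=\mathbb F_p$ with $p>\max(d,H)$. For a form $G$ over $K$ of degree between $3$ and $d$, possibly zero,*
$$H^{-|I|}\sum_{h\in\mathbb Z^I,\ |h|\le H}H^{-\kappa(D_hG)}\ll_{n,d}H^{-\kappa_I(G)}.$$

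*Proof.* Let $M(x)$ be the $n\times|I|$ matrix $(\partial_j\partial_iG(x))_{j\le n,\,i\in I}$, so that $\nabla D_hG(x)=M(x)h$. Consider the cones
$$V=\{(x,h)\in\mathbb A^n\times\mathbb A^I:M(x)h=0\},\qquad V'=\{(x,x')\in\mathbb A^{2n}:M(x)^{\mathsf T}x'=0\}.$$
Stratifying by rank shows that both have codimension
$$\min_r\big(r+\operatorname{codim}\{x:\operatorname{rank}M(x)=r\}\big),$$
where the minimum is over nonempty strata. By Euler's identity, $V'$ meets the diagonal $x=x'$ in a set of codimension $n+\kappa_I(G)$ in $\mathbb A^{2n}$. So (3.1) gives $\operatorname{codim}V=\operatorname{codim}V'\ge\kappa_I(G)$.

Let $W_s=\{h\in\mathbb A^I:\kappa(D_hG)\le s\}$. Upper semicontinuity of fibre dimension, applied to the universal family of forms over $\mathbb Z$, shows that $W_s$ is defined by polynomials of degree $O_{n,d}(1)$. The fibres of $V$ over $W_s$ have dimension at least $n-s$, so
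$$\dim W_s\le|I|-\kappa_I(G)+s.$$

An algebraic set of dimension $t$, defined by polynomials of bounded degree, has $O(|\mathcal S|^t)$ points with all coordinates in a given finite set $\mathcal S$. This follows by slicing with coordinate hyperplanes and using Bézout's inequality. Also, reduction modulo $p$ is at most three-to-one on $[-H,H]$. Hence $O(H^{|I|-\kappa_I(G)+s})$ of our vectors $h$ have $\kappa(D_hG)=s$. Summing over $0\le s\le n$ proves the lemma. ∎

## 4. Differencing

In this section $F$ is any integral form of degree $d\ge3$, and (1.1) is not assumed.

Let $I\subset\{1,\dots,n\}$ be nonempty. Write $x=(y,v)$, where $y$ consists of the coordinates in $I$. For $\Phi:\mathbb Z^n\to\mathbb R$ define
$$E_I(\Phi)=\max_{\mathcal B}\ X^{-n-|I|}\sum_v\Big|\sum_{y:\,(y,v)\in\mathcal B}e(\Phi(y,v))\Big|^2\le1,$$
where the maximum is over boxes $\mathcal B\subset[1,X]^n$. Given $1\le k\le d-2$ and $1\le Y\le X$, put
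$$H_i=Y^{2^{i-k-1}}\quad(1\le i\le k),\qquad H=H_1\cdots H_k=Y^{1-2^{-k}}.\tag{4.1}$$

**Lemma 4.1.** *Let $K=\mathbb Q$, or $K=\mathbb F_p$ with $p\ge X$. Let $q_i\le X/H_i$ be positive integers, and let $C\ge1$. Suppose that for all $h_i\in\mathbb Z^n$ with $|h_i|\le H_i$ and all boxes $\mathcal B\subset[1,X]^n$,*
$$\Big|\sum_{x\in\mathcal B}e\big(\Delta_{q_1h_1}\cdots\Delta_{q_kh_k}\Phi(x)\big)\Big|\le CX^nY^{-\kappa(D_{h_1}\cdots D_{h_k}F)/2},$$
*where $\kappa$ is computed over $K$. Then $E_I(\Phi)\ll CY^{-\kappa_I(F)/2^k}$.*

*Proof.* Let $f:\mathbb Z^s\to\mathbb C$ be supported in $[1,X]^s$. Averaging over translates and applying the Cauchy–Schwarz inequality gives
$$\Big|\sum_yf(y)\Big|^2\ll X^sH_i^{-2s}\sum_{a,a'\in[1,H_i]^s}\ \sum_yf\big(y+q_i(a-a')\big)\overline{f(y)},\tag{4.2}$$
since $q_iH_i\le X$. Put
$$M_i=\max_{\mathcal B}X^{-n}\Big|\sum_{x\in\mathcal B}e(\Delta_{q_1h_1}\cdots\Delta_{q_ih_i}\Phi(x))\Big|,\qquad G_i=D_{h_1}\cdots D_{h_i}F.$$
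An intersection of boxes is a box, so (4.2) with $s=n$ gives
$$M_{i-1}^2\ll H_i^{-n}\sum_{|h_i|\le H_i}M_i\qquad(2\le i\le k).$$
By hypothesis $M_k\le CH_k^{-\kappa(G_k)}$. Since $H_i=H_{i-1}^2$, Lemma 3.2 and downward induction give $M_i\ll CH_i^{-\kappa(G_i)}$ for $1\le i\le k$.

Now apply (4.2) with $s=|I|$ and $i=1$ to the inner sum in $E_I(\Phi)$. Sum over $v$ before taking absolute values. With Lemma 3.2 this gives
$$E_I(\Phi)\ll H_1^{-|I|}\sum_{h_1\in\mathbb Z^I,\ |h_1|\le H_1}M_1\ll CH_1^{-\kappa_I(F)}.$$
Finally, $H_1=Y^{2^{-k}}$, and $\kappa_I(F)$ is the same over $\mathbb F_p$ as over $\mathbb Q$ for all large $p$. ∎

**Lemma 4.2.** *Let $\Phi-\gamma F$ be a real polynomial of degree less than $d$, and suppose that $R=\operatorname{ht}(\gamma)\le X^{1/2}$. Then, uniformly in the lower-order terms,*
$$E_I(\Phi)\ll L^nR^{-\kappa_I(F)/(2^{d-1}-1)}.$$
*In particular, for every box $\mathcal B\subset[1,X]^n$,*
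$$\sum_{x\in\mathcal B}e(\Phi(x))\ll X^nL^nR^{-\kappa(F)/(2^d-2)}.\tag{4.3}$$

*Proof.* Take $k=d-2$ and $K=\mathbb Q$. For $|h_i|\le H_i$, let $M$ be the Hessian of the quadratic form $G=D_{h_1}\cdots D_{h_k}F$. It is an integer matrix of rank $\kappa(G)$, and $|Mh|\le C_0H|h|$ for some $C_0=C_0(F)\ge1$.

Put $c_0=\min(C_0^{-1},2^{2-d})$. We may assume $c_0R\ge1$. Choose $Y\in[1,R]$ so that
$$HY=Y^{2-2^{2-d}}=c_0R.$$
Write $\gamma=a/r+\zeta$ with $\max(r,X^dr|\zeta|)=R$. The minimality in the definition of height forces $(a,r)=1$. Since $H_i\le X^{1/4}$ and $r\le X^{1/2}$, we can choose $q_i\equiv1\pmod r$ in $[X/(2H_i),X/H_i]$. Put $q=q_1\cdots q_k$. We claim that
$$\|\nu q\gamma\|\ge Y/X^2\qquad\text{for all integers }1\le\nu<R.\tag{4.4}$$

Indeed, $|\nu q\zeta|\le R^2/(rX^2)\le1/(2r)$. If $r\nmid\nu$, then $\|\nu q\gamma\|\ge1/(2r)\ge Y/X^2$. If $r\mid\nu$, then $r<R$, so $X^dr|\zeta|=R$ and
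$$\|\nu q\gamma\|=|\nu q\zeta|\ge\frac{qR}{X^d}\ge\frac{2^{2-d}R}{HX^2}\ge\frac Y{X^2}.$$

The differenced phase in Lemma 4.1 is $q\gamma G$ plus a polynomial of degree at most one. Apply (B) to the matrix $q\gamma M$. If $|h|<Y$ then $|Mh|<R$, so by (4.4) every $h$ counted by $\mathcal N(Y)$ has $Mh=0$. Hence $\mathcal N(Y)\ll Y^{n-\kappa(G)}$, and Lemma 4.1 applies with $C\ll L^n$.

Since $Y^{2^{-k}}=(c_0R)^{1/(2^{d-1}-1)}$, the first assertion follows. The second follows from the case $I=\{1,\dots,n\}$. ∎

The next lemma is a sharp-cutoff version of a lemma in [DW, §2].

**Lemma 4.3.** *Let $p\in[X,2X^2]$ be prime and $2\le\ell\le d$. Let $g\in\mathbb Z[x]$ have degree at most $\ell$, let $G$ be its part of degree $\ell$ reduced modulo $p$, and put $c=\kappa(G)$. Let $\psi\in\mathbb R[x]$ have degree at most $d$, with coefficients of degree $j$ of size $O(X^{-j})$ for each $j\ge2$. Then for every box $\mathcal B\subset[1,X]^n$,*
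$$\sum_{x\in\mathcal B}e\big(g(x)/p+\psi(x)\big)\ll X^nL^{2n}(\sqrt p/X)^c.$$

*Proof.* We may assume $c\ge1$. By Bertini's theorem, $G(Us)$ is a nonsingular form in $s=(s_1,\dots,s_c)$ for a generic $n\times c$ matrix $U$ over $\overline{\mathbb F}_p$. Its discriminant is therefore a nonzero polynomial of bounded degree in the entries of $U$. As $p$ is large, this polynomial is nonzero modulo $p$ at some integer matrix $U$ with entries $O(1)$. Fix this $U$.

With $\Psi=g/p+\psi$, our sum equals
$$\lfloor X\rfloor^{-c}\sum_{|x|\ll X}\ \sum_{s\in[1,X]^c}1_{\mathcal B}(x+Us)\,e(\Psi(x+Us)).$$
On $\mathbb Z^n$ we can write $1_{\mathcal B}(x)=\int_{\mathbb T^n}b(\xi)e(\xi\cdot x)\,d\xi$ with $\int|b|\ll L^n$. For fixed $x$ and $\xi$, partial summation in $s$ removes the terms of $\psi$ of degree at least $2$ at the cost of a bounded factor. So it suffices to prove
$$\sum_{s\in\mathcal B'}e\big(g(x+Us)/p+\zeta\cdot s\big)\ll p^{c/2}L^c$$
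for all boxes $\mathcal B'\subset[1,X]^c$ and all $\zeta\in\mathbb R^c$.

Since $\ell\ge2$, (A) shows that every Fourier coefficient of $s\mapsto e(g(x+Us)/p)$ on $\mathbb F_p^c$ is $O(p^{-c/2})$. The last sum is therefore
$$\ll p^{-c/2}\prod_{i=1}^c\sum_{v\bmod p}\min\big(X,\|\zeta_i+v/p\|^{-1}\big)\ll p^{-c/2}(X+p\log p)^c\ll p^{c/2}L^c.\qquad∎$$

## 5. Two frequencies

From now on assume (1.1), and fix $I,J$ as in Lemma 3.1. For $\alpha,\beta\in\mathbb T$ and $u\in\mathbb Z^n$ put $\Phi_u(x)=\alpha F(x)-\beta F(x+u)$. Define
$$\delta(\alpha,\beta)=\max_{|u|\le X}\ \max\{E_I(\Phi_u),E_J(\Phi_u)\}^{\frac m{4(m+1)}}.\tag{5.1}$$
This is a continuous function with values in $[0,1]$. We will show that its integral over $\beta$ is essentially $O(X^{-d})$, once $\mathbb T$ has been divided into boundedly many classes.

**Lemma 5.1.** *Let $r_1,\dots,r_W$ be positive integers of size $X^{O(1)}$, with no value occurring more than $M$ times. If $X^{-O(1)}\le\theta\le1/4$, then*
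$$\int_{\mathbb T}\big|\#\{i:\|r_i\gamma\|\le\theta\}-2\theta W\big|^2d\gamma\ll X^\varepsilon\theta MW.$$

*Proof.* The function $\chi(\gamma)=1_{\|\gamma\|\le\theta}-2\theta$ has mean zero, and $\hat\chi(\nu)\ll\min(\theta,1/|\nu|)$. For $r'\le r$ and $g=(r,r')$, Parseval's identity gives
$$\Big|\int_{\mathbb T}\chi(r\gamma)\chi(r'\gamma)\,d\gamma\Big|\le\sum_{j\ne0}|\hat\chi(jr'/g)\,\hat\chi(jr/g)|\ll\sum_{j\ge1}\min(\theta,1/j)\frac g{jr}\ll\theta L\,\frac gr .$$
Now sum over pairs of indices. The sum $\sum_{r'\le r}(r,r')/r$ is at most the number of divisors of $r$, which is $O(X^\varepsilon)$. ∎

**Lemma 5.2.** *Let $2\le\ell\le d-1$, $k=d-\ell$ and $1\le Y\le X$. With $H$ as in (4.1), put $Z=X^{\ell-2}YH$. There is a set $\mathcal E\subset\mathbb T$ of measure $O(X^{\varepsilon-d}Z^2)$ with the following property. For each $\alpha\notin\mathcal E$,*
$$\delta(\alpha,\beta)\ll L^nY^{-m/2^{k+2}}\tag{5.2}$$
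*for all $\beta$ outside a set of measure $O(X^{\varepsilon-d}Z^2)$ if $\ell=2$, and $O(X^{\varepsilon-d}Z^3)$ if $\ell\ge3$.*

*Proof.* Put $P=X^2/Y$, $\theta=1/(4Z)$ and $\gamma=\alpha-\beta$. Let $\mathcal Q$ be the set of tuples $(p,q_1,\dots,q_k)$ in which $p\in(P,2P]$ is prime and the $q_i$ are integers in $[1,X/H_i]$. Write $q=q_1\cdots q_k$. We have
$$|\mathcal Q|\gg\frac{PX^k}{HL}=\frac{X^d}{ZL},\qquad PZ=HX^\ell.\tag{5.3}$$
If $\ell=2$, let $\mathcal Q_\alpha=\mathcal Q$. If $\ell\ge3$, let $\mathcal Q_\alpha$ consist of the tuples with $\|pq\alpha\|\le\theta$.

*Step 1. The bound (5.2) holds if some tuple in $\mathcal Q_\alpha$ satisfies*
$$\|pq\gamma\|\le\theta\qquad\text{and}\qquad\|q\gamma\|>\theta/P.\tag{5.4}$$

Let $|h_i|\le H_i$ and $|u|\le X$. For a polynomial $f$, Taylor's formula reads
$$q_i^{-1}\Delta_{q_ih_i}f=\sum_{\nu\ge1}q_i^{\nu-1}D_{h_i}^\nu f/\nu!.$$
Apply it $k$ times, using $q_iH_i\le X$. It shows that
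$$G^*=q^{-1}\Delta_{q_1h_1}\cdots\Delta_{q_kh_k}F$$
is an integer polynomial of degree at most $\ell$, whose part of degree $\ell$ is $G=D_{h_1}\cdots D_{h_k}F$. It also shows that the coefficients of degree $j$ of $G^*(x)$, and hence of $G^*(x+u)$, are $O(HX^{\ell-j})$. Now
$$\Delta_{q_1h_1}\cdots\Delta_{q_kh_k}\Phi_u(x)=q\gamma\,G^*(x+u)+q\alpha\big(G^*(x)-G^*(x+u)\big),\tag{5.5}$$
and the last bracket has degree less than $\ell$.

By (5.4), $|q\gamma-b/p|\le\theta/p$ for an integer $b$ not divisible by $p$. If $\ell\ge3$, we also have $|q\alpha-a/p|\le\theta/p$ for an integer $a$. If $\ell=2$, the last term of (5.5) has degree at most one, and no approximation to $q\alpha$ is needed. By (5.3), $(\theta/p)HX^{\ell-j}\le X^{-j}$.

In both cases, then, (5.5) has the form $g/p+\psi$ of Lemma 4.3, and the part of $g$ of degree $\ell$ is $bG$. Since $\sqrt p/X\ll Y^{-1/2}$, Lemma 4.1 applies with $K=\mathbb F_p$ and $C\ll L^{2n}$. It gives
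$$E_I(\Phi_u),\ E_J(\Phi_u)\ll L^{2n}Y^{-(m+1)/2^k},$$
which implies (5.2).

*Step 2. Such a tuple usually exists.*

Let $\mathcal E=\{\alpha:|\mathcal Q_\alpha|<\theta|\mathcal Q|\}$, which is empty if $\ell=2$. Each value of $pq$ arises from $O(X^\varepsilon)$ tuples. So Lemma 5.1 and Chebyshev's inequality give
$$\operatorname{meas}\mathcal E\ll\frac{X^\varepsilon}{\theta|\mathcal Q|}\ll X^{\varepsilon-d}Z^2.$$

Fix $\alpha\notin\mathcal E$, put $W=|\mathcal Q_\alpha|$, and let $\gamma$ vary over $\mathbb T$. We apply Lemma 5.1 twice.

* The number of tuples in $\mathcal Q_\alpha$ with $\|pq\gamma\|\le\theta$ has mean $2\theta W$ and variance $O(X^\varepsilon\theta W)$.
* The number with $\|q\gamma\|\le\theta/P$ has mean $2\theta W/P$. Each value of $q$ arises from $O(X^\varepsilon P)$ tuples, so its variance is also $O(X^\varepsilon\theta W)$.

Outside a set of measure $O(X^\varepsilon/(\theta W))$, the first number exceeds $\theta W$ and the second does not. Then some tuple satisfies (5.4). We have $W=|\mathcal Q|$ if $\ell=2$, and $W\ge\theta|\mathcal Q|$ if $\ell\ge3$. The stated measures follow from (5.3). ∎

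**Lemma 5.3.** *For each $s\in(0,d]$ there is a set $\mathcal E(s)$ of measure $O(X^{s-d+\varepsilon})$ with the following property. For each $\alpha\notin\mathcal E(s)$, we have $\delta(\alpha,\beta)\ll L^nX^{-s}$ for all $\beta$ outside a set of measure $O(X^{s-d+\varepsilon})$.*

*Proof.* Put $\mu=m/2^d$, and take $Y=X^t$ in Lemma 5.2. Then
$$Y^{m/2^{k+2}}=X^{t\mu2^{\ell-2}},\qquad Z=X^{\ell-2+t(2-2^{\ell-d})}.$$

If $s\le\mu$, take $\ell=2$ and $t=s/\mu$. Then $Z^2=X^{4(2^d-2)s/m}\le X^s$, as required. This covers every $s$ when $d\le5$, since then $\mu=d$.

Now let $d\ge6$ and $s>\mu$. Here $\mu=6(1-2^{1-d})$ and $s\le d\le\mu2^{d-3}$. So we may write $s=t\mu2^{\ell-2}$ with $3\le\ell\le d-1$ and $1/2<t\le1$. Using $1<2t$ and $2\ell-2\le2^{\ell-1}$, we find
$$\ell-2+t(2-2^{\ell-d})\le t(2\ell-2-2^{\ell-d})\le t2^{\ell-1}(1-2^{1-d})=s/3.$$
Thus $Z^3\le X^s$, as required. ∎

For a measurable set $\mathcal A\subset\mathbb T$ put
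$$\Theta(\mathcal A)=\sup_{\alpha\in\mathcal A}\int_{\mathcal A}\delta(\alpha,\beta)\,d\beta .$$

**Proposition 5.4.**

(a) *We have $\Theta(\{\alpha:\operatorname{ht}(\alpha)\le X^{1/5}\})\ll X^{-d}L^{n+1}$.*

(b) *For every $\varepsilon>0$ there is a partition of $\mathbb T$ into $O_\varepsilon(1)$ measurable sets $\mathcal A$, each with $\Theta(\mathcal A)\ll X^{-d+\varepsilon}$.*

*Proof.* (a) For $\alpha,\beta$ in this set, (2.1) gives $\operatorname{ht}(\alpha-\beta)\le X^{1/2}$. The part of $\Phi_u$ of degree $d$ is $(\alpha-\beta)F$, so Lemma 4.2 gives
$$\delta(\alpha,\beta)\ll L^n\operatorname{ht}(\alpha-\beta)^{-m/(2^{d+1}-4)}\le L^n\operatorname{ht}(\alpha-\beta)^{-2}.$$
By (2.1), each of the $O(L)$ dyadic ranges for $\operatorname{ht}(\alpha-\beta)$ contributes $O(X^{-d}L^n)$ to the integral.

(b) Fix a large integer $j_0$ and put $\tau=d/j_0$. Let $\mathcal E_j=\mathcal E(j\tau)$ for $1\le j\le j_0$, and let $\mathcal E_{j_0+1}=\mathbb T$. The sets $\mathcal A_j=\mathcal E_j\setminus\bigcup_{i<j}\mathcal E_i$ partition $\mathbb T$, and $\operatorname{meas}\mathcal A_j\ll X^{j\tau-d+\varepsilon}$.

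Fix $\alpha\in\mathcal A_j$. For $1\le i<j$ we have $\alpha\notin\mathcal E_i$; let $\mathcal C_i$ be the exceptional set of $\beta$ in Lemma 5.3 with $s=i\tau$. Put $\mathcal C_j=\mathcal A_j$.

If $\beta\in\mathcal A_j$ and $i$ is the least index with $\beta\in\mathcal C_i$, then $\delta(\alpha,\beta)\ll L^nX^{-(i-1)\tau}$. For $i=1$ this is the trivial bound. Hence
$$\int_{\mathcal A_j}\delta(\alpha,\beta)\,d\beta\ll\sum_{i\le j}L^nX^{-(i-1)\tau}X^{i\tau-d+\varepsilon}\ll L^nX^{-d+\tau+\varepsilon}.$$
As $\tau$ and $\varepsilon$ are arbitrarily small, this proves (b). ∎

## 6. Almost orthogonality and the minor arcs

For a matrix, $\|\cdot\|$ denotes the operator norm on $\ell^2$. It is at most the Hilbert–Schmidt norm $\|\cdot\|_{\rm HS}$. We use the continuous Cotlar–Stein lemma (see [S, Ch. VII]), and recall its proof.

**Lemma 6.1.** *Let $(T_\alpha)_{\alpha\in\mathbb T}$ be a continuous family of matrices with $\|T_\alpha\|\le1$, and put*
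$$\omega(\alpha,\beta)=\max\{\|T_\alpha^*T_\beta\|,\|T_\alpha T_\beta^*\|\}^{1/2}.$$
*Let $\mathcal A\subset\mathbb T$ be measurable, with $\int_{\mathcal A}\omega(\alpha,\beta)\,d\beta\le M$ for all $\alpha\in\mathcal A$. Then for all vectors $a,b$,*
$$\int_{\mathcal A}|a^{\mathsf T}T_\alpha b|\,d\alpha\le M\|a\|_2\|b\|_2 .$$

*Proof.* The left side equals $a^{\mathsf T}Tb$, where $T=\int_{\mathcal A}c(\alpha)T_\alpha\,d\alpha$ for a measurable function $c$ with $|c|=1$. For $j\ge1$,
$$\|T\|^{2j}=\|(T^*T)^j\|\le\int_{\mathcal A^{2j}}\|T_{\alpha_1}^*T_{\alpha_2}T_{\alpha_3}^*\cdots T_{\alpha_{2j}}\|\,d\alpha_1\cdots d\alpha_{2j}.$$
Group adjacent factors in the two possible ways and take the geometric mean of the two bounds. This bounds the integrand by $\prod_{i<2j}\omega(\alpha_i,\alpha_{i+1})$. So $\|T\|^{2j}\le M^{2j-1}$, and we let $j\to\infty$. ∎

Assume the hypotheses of Theorem 3. Write $x=(y,z,t)$, with $y\in[1,X]^I$, $z\in[1,X]^J$ and $t=x_n$. Put $\lambda(t)=\Lambda(t)1_{\mathcal I}(t)/L$, so that $|\lambda|\le1$ on $[1,X]$. Define matrices with rows indexed by $y$ and columns indexed by $z$:
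$$T_{\alpha,t}(y,z)=X^{-(n-1)/2}e(\alpha F(y,z,t)),\qquad T_\alpha=\frac1X\sum_{1\le t\le X}\lambda(t)T_{\alpha,t}.$$
Then $\|T_\alpha\|\le\|T_\alpha\|_{\rm HS}\le1$. The exponential sum in Theorem 3 is
$$S(\alpha)=LX^{(n+1)/2}\,a^{\mathsf T}T_\alpha b,\tag{6.1}$$
where $a(y)=\prod_{i\in I}a_i(y_i)$ and $b(z)=\prod_{i\in J}a_i(z_i)$. Note that $\|a\|_2\|b\|_2\le X^{(n-1)/2}$.

**Lemma 6.2.** *If $\|T_\alpha\|\le\rho$ for all $\alpha\in\mathcal A$, then*
$$\int_{\mathcal A}|S(\alpha)|\,d\alpha\ll LX^n\rho^{1/(m+1)}\,\Theta(\mathcal A).$$

*Proof.* By the triangle and Cauchy–Schwarz inequalities,
$$\|T_\alpha^*T_\beta\|^2\le X^{-2}\sum_{t,t'}\|T_{\alpha,t}^*T_{\beta,t'}\|_{\rm HS}^2=X^{-2n}\sum_{v,v'}\Big|\sum_ye\big(\alpha F(y,v)-\beta F(y,v')\big)\Big|^2,$$
where $v=(z,t)$ and $v'=(z',t')$.

Write $v'=v+u$, and extend $u$ by zero on $I$. There are $O(X^{n-|I|})$ values of $u$. For each of them $(y,v)$ runs over a box in $[1,X]^n$, so the sum over $v$ is at most $X^{n+|I|}E_I(\Phi_u)$. Thus
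$$\|T_\alpha^*T_\beta\|^2\ll\max_{|u|\le X}E_I(\Phi_u).$$
Interchanging $y$ and $z$ gives $\|T_\alpha T_\beta^*\|^2\ll\max_{|u|\le X}E_J(\Phi_u)$.

By (5.1), therefore, $\omega^{m/(m+1)}\ll\delta$. On $\mathcal A\times\mathcal A$ we also have $\omega\le\rho$, so $\omega\ll\rho^{1/(m+1)}\delta$ there. Now apply Lemma 6.1 and (6.1). ∎

**Lemma 6.3.**

(a) *There is $\eta>0$ such that $\|T_\alpha\|\ll X^{-\eta}$ whenever $\operatorname{ht}(\alpha)>X^{1/5}$.*

(b) *For every $A>0$ there is $B>0$ such that $\|T_\alpha\|\ll L^{-A}$ whenever $\operatorname{ht}(\alpha)>L^B$.*

*Proof.* With $x'=(y,z)$ we have
$$\|T_\alpha\|^2\le\|T_\alpha\|_{\rm HS}^2=X^{-n-1}\sum_{x'}\Big|\sum_t\lambda(t)e(\alpha F(x',t))\Big|^2.\tag{6.2}$$

*Case 1: the coefficient $c$ of $t^d$ in $F$ is nonzero.* The inner phase has leading coefficient $\gamma=c\alpha$, and $\operatorname{ht}(\gamma)\ge\operatorname{ht}(\alpha)/|c|$. Higher prime powers are negligible, so it suffices to bound the inner sum over primes $t\le X'$, for each $X'\le X$.

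If $1\le R<\operatorname{ht}(\gamma)$, Dirichlet's theorem gives coprime $a,r$ with $r\le X^d/R$ and $|r\gamma-a|<RX^{-d}$. By the definition of height, $r>R$.

For (a), take $R=X^{1/6}$. Harman's bound in (D) saves a power of $X$ when $X'\ge X^{1-1/(12d)}$. The trivial bound does so for smaller $X'$.

For (b), take $R=L^{B-1}$. Then $|\gamma-a/r|<X^{-d}$, so partial summation removes the factor $(\log t/L)\,e((\gamma-a/r)t^d)$. If $B\ge\sigma(A,d)+dA+1$, Hua's bound in (D) applies to all partial sums of length at least $XL^{-A}$. Shorter sums are bounded trivially. So the inner sum is $O(XL^{-A})$.

*Case 2: $c=0$.* Since $t$ occurs in $F$, some monomial of $F$ involves both $t$ and $x'$. Hence
$$F^\square=F(x',t)-F(x',t')-F(x'',t)+F(x'',t')$$
is a nonzero form of degree $d$ in $2n$ variables, as one sees by setting $x''=0$ and $t'=0$. Expand the square in (6.2) and apply the Cauchy–Schwarz inequality in $(t,t')$. This gives
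$$\|T_\alpha\|^4\le X^{-2n}\sum_{x',x'',t,t'}e(\alpha F^\square).$$
Part (a) now follows from (C). Part (b) follows from (a) and from (4.3) applied to $F^\square$, since $\kappa(F^\square)\ge1$. ∎

**Proof of Theorem 3.** Let $A'>0$, and take $B$ from Lemma 6.3(b) with $A'$ in place of $A$. By Lemma 6.2 and Proposition 5.4(a),
$$\int_{L^B<\operatorname{ht}(\alpha)\le X^{1/5}}|S(\alpha)|\,d\alpha\ll X^{n-d}L^{n+2-A'/(m+1)}.$$
Next, intersect each set in Proposition 5.4(b) with $\{\operatorname{ht}(\alpha)>X^{1/5}\}$. Lemmas 6.2 and 6.3(a) give
$$\int_{\operatorname{ht}(\alpha)>X^{1/5}}|S(\alpha)|\,d\alpha\ll LX^{n-d+\varepsilon-\eta/(m+1)}.$$
Take $A'=(m+1)(A+n+2)$ and $\varepsilon=\eta/(2m+2)$. ∎

## 7. The major arcs

**Lemma 7.1.** *We have $S_q(a)\ll q^{-3}$ for $(a,q)=1$, and $\Omega(\xi)\ll(1+|\xi|)^{-3}$ uniformly in $\mathfrak B$.*

*Proof.* Put $D=2^d-2$. Then $D\ge2d$, and $\kappa(F)>8D$ by (1.1).

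We first record a bound for complete sums. Let $\Phi$ be a polynomial of degree at most $d$ in $s$ variables, with coefficients in $q^{-1}\mathbb Z$. Suppose that its part of degree $d$ is $(a/q')G$, where $G$ is a fixed integral form, $q'\mid q$ and $(a,q')=1$. For $X=q^2$ we have $\operatorname{ht}(a/q')=q'$. So (4.3) and periodicity give
$$q^{-s}\sum_{x\bmod q}e(\Phi(x))\ll_G q^\varepsilon(q')^{-\kappa(G)/D}.\tag{7.1}$$

Let $q=p^t$ with $t\ge2d$. Write $x=x_0+py$ with $x_0\in[1,p-1]^n$, and apply (7.1) in $y$ with $G=F$ and $q'=p^{t-d}\ge q^{1/2}$. This gives
$$S_q(a)\ll q^{\varepsilon-\kappa(F)/(2D)}\ll q^{-4}.$$

Now let $q=p^t$ with $t<2d$. Use inclusion–exclusion over the set $\mathcal U$ of coordinates required to be divisible by $p$. Let $F_{\mathcal U}$ be the form in the other variables obtained by setting these coordinates to zero. The locus $V_F^*$ contains the cone
$$\{x:\ \nabla F_{\mathcal U}=0,\quad x_i=\partial_iF=0\ \ (i\in\mathcal U)\}.$$
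So (3.1) gives $\kappa(F)\le\kappa(F_{\mathcal U})+2|\mathcal U|$. Fix the coordinates in $\mathcal U$, and apply (7.1) to the others with $q'=q$. Since $p\ge q^{1/D}$, the contribution of $\mathcal U$ to $S_q(a)$ is
$$\ll p^{-|\mathcal U|}q^{\varepsilon-\kappa(F_{\mathcal U})/D}\le q^{\varepsilon-(|\mathcal U|+\kappa(F_{\mathcal U}))/D}\le q^{\varepsilon-\kappa(F)/(2D)}\ll q^{-4}.$$
The Chinese remainder theorem now gives $S_q(a)\ll q^{-4+\varepsilon}$ for all $q$.

Finally, for large $|\xi|$ take $X=|\xi|^5$ and $\gamma=\xi X^{-d}$, so that $\operatorname{ht}(\gamma)=|\xi|$. Comparison with a Riemann sum and (4.3) give
$$\Omega(\xi)=X^{-n}\sum_{x\in X\mathfrak B}e(\gamma F(x))+O(|\xi|/X)\ll|\xi|^{-4}.\qquad∎$$

**Proof of Theorem 1.** Absolute convergence follows from Lemma 7.1. Relabel the variables so that $x_n$ occurs in $F$, and put
$$S_\Lambda(\alpha)=\sum_{x\in X\mathfrak B}\Lambda(x_1)\cdots\Lambda(x_n)e(\alpha F(x)).$$
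The count in the theorem is $\int_{\mathbb T}S_\Lambda(\alpha)e(-\alpha N)\,d\alpha$.

Apply Theorem 3 with $A+n$ in place of $A$, taking each $a_i$ to be $\Lambda/L$ restricted to an interval. For a suitable $B\ge A$ and $Q=L^B$, the set $\{\operatorname{ht}(\alpha)>Q\}$ then contributes $O(X^{n-d}L^{-A})$.

The remaining set is the disjoint union of the arcs
$$\alpha=a/q+\xi X^{-d},\qquad q\le Q,\quad(a,q)=1,\quad|\xi|\le Q/q.$$
On these arcs, split each variable into residue classes modulo $q$, and apply the Siegel–Walfisz theorem and partial summation. For every $C>0$ this gives
$$S_\Lambda(\alpha)=X^nS_q(a)\Omega(\xi)+O_{B,C}(X^nL^{-C}),$$
uniformly in $\mathfrak B$. Take $C=A+2B$. By (2.1), the arcs contribute
$$X^{n-d}\sum_{q\le Q}\sum_{\substack{a\bmod q\\(a,q)=1}}S_q(a)e(-aN/q)\int_{|\xi|\le Q/q}\Omega(\xi)e(-\xi N/X^d)\,d\xi+O(X^{n-d}L^{-A}).$$
By Lemma 7.1, completing the integrals changes the double sum by
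$$O\Big(\sum_{q\le Q}q^{-2}(q/Q)^2\Big)=O(Q^{-1}).$$
Completing the sum over $q$ also costs $O(Q^{-1})$. ∎

**Proof of Corollary 2.** For $0<t\le1$ we have
$$w_i(t)=w_i(1)-\int_0^1w_i'(s)1_{(0,s]}(t)\,ds.$$
Theorem 1 and Lemma 7.1 are uniform in the box, so we may integrate them over the boxes $\prod_i(0,s_i]$. This gives the asymptotic formula with $c(F,w)=\mathfrak S(0)\mathfrak J_w(0)$, where $\mathfrak J_w$ is defined like $\mathfrak J$ from
$$\Omega_w(\xi)=\int_{[0,1]^n}w(t)e(\xi F(t))\,dt\ll(1+|\xi|)^{-3}.$$

By multiplicativity and orthogonality, $\mathfrak S(0)=\prod_p\sigma_p$, where
$$\sigma_p=\lim_{t\to\infty}\frac{p^t}{\varphi(p^t)^n}\#\{x\in((\mathbb Z/p^t\mathbb Z)^\times)^n:F(x)\equiv0\bmod p^t\}=1+O(p^{-2}).$$
Under the $p$-adic hypotheses, Hensel's lemma gives $\sigma_p>0$ for every $p$. So $\mathfrak S(0)>0$.

By Fourier inversion, $\mathfrak J_w$ is the continuous density of the image of the measure $w(t)\,dt$ under $F$. Suppose that $w>0$ at a nonsingular zero in $(0,1)^n$. By the implicit function theorem, the image measure gives mass $\gg\eta$ to $[-\eta,\eta]$ for small $\eta$. So $\mathfrak J_w(0)>0$.

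In [Y2] the weights are $w_i(t)=\omega(t-x_{0,i})$. Here $x_0\in(0,1)^n$ is a nonsingular zero, and $\omega\ge0$ is smooth with support an interval centred at $0$. For each $i$, the set of $s$ with $w_i(sx_{0,i})>0$ is open and dense in a neighbourhood of $1$. Hence $w$ is positive at some nonsingular zero $sx_0\in(0,1)^n$, and the last assertion follows. ∎
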